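\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mP}{\mathcal{P}}

\begin{document}

\title{Irreducibility in bounded height, by counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of the theorem of Bary-Soroker and Kozma that a random monic polynomial of large degree with coefficients in $\{1,\ldots,L\}$ is irreducible with high probability. Their hypothesis that $L$ has four distinct prime factors is not needed: the proof works for every $L\ge2$. It reverses one factor and counts residues modulo $L$.
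\end{abstract}

\maketitle

\section{Introduction}
A polynomial with random integer coefficients is expected to be irreducible over $\QQ$. If the degree is fixed and the range of the coefficients grows, this is classical, see van der Waerden \cite{W}. We consider the opposite regime, the \emph{restricted coefficients model}, in which the range is fixed and the degree grows. Here Odlyzko and Poonen \cite{OP} conjectured irreducibility for coefficients $0,1$ and constant term $1$, and Konyagin \cite{Kon} showed that such polynomials rarely have a divisor of degree below $cn/\log n$, where $n$ is the degree.

Bary-Soroker and Kozma \cite[Theorem~1]{BK} proved irreducibility for coefficients uniform in $\{1,\ldots,L\}$, provided that $L$ has at least four distinct prime factors. We prove their theorem without this proviso.

\begin{theorem}\label{thm:irred}
Fix an integer $L\ge2$. Choose $\zeta_0,\ldots,\zeta_{n-1}$ independently and uniformly from $\{1,\ldots,L\}$, and put
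\[
f=X^n+\sum_{i=0}^{n-1}\zeta_iX^i .
\]
Then $\PP(f\text{ is irreducible over }\QQ)\to1$ as $n\to\infty$.
\end{theorem}

The proof in \cite{BK} reduces $f$ modulo four primes and then rests on two substantial results. One is the comparison of random polynomials over finite fields with random permutations \cite{ABT}. The other is that four random permutations rarely have large invariant sets of a common size \cite{PPR,EFG}. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} added Fourier analysis and a sieve to the four-prime method, and reached all $L\ge35$ with error term $n^{-c}$. Breuillard and Varj\'u \cite{BV} treated general distributions under the Riemann hypothesis for Dedekind zeta functions. For $2\le L\le34$ we know of no earlier unconditional proof.

The proof below uses nothing about factorization over finite fields, permutations or primes. It quotes only two textbook inequalities, those of Hoeffding and of Erd\H os--Littlewood--Offord. Divisors of bounded degree are easy to exclude, and all others are covered by a single estimate.

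\begin{theorem}\label{thm:divisor}
There are $C,c>0$, depending only on $L$, such that the polynomial $f$ of Theorem~\ref{thm:irred} satisfies, for all $1\le k\le n/2$,
\[
\PP(f\text{ has a divisor of degree }k)\le L^{-\lfloor k/4\rfloor}+Ce^{-cn^{1/3}} .
\]
\end{theorem}

Here is the idea. If $f=gh$ with $\deg h=k$, then $f$ is determined by $g$ and $h$ modulo $L$. There are $L^n$ such pairs of residues, exactly as many as there are polynomials $f$, so we must show that few pairs occur. Let $h^*$ be $h$ written backwards and let $u=gh^*$. The coefficients of $u$ have the same sum and the same sum of squares as those of $f$, and this usually forces nearly all of them into $\{1,\ldots,L\}$. Now
\[
f/u=h/h^*=u^*/f^*,
\]
so the top coefficients of $f$ and $u$ dictate a linear relation between their bottom coefficients. Unless $h$ is close to being symmetric, this relation can rarely be satisfied inside $\{1,\ldots,L\}$.

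The closest earlier work is Kogler's recent proof of the Odlyzko--Poonen conjecture \cite{Kog}, whose arguments he attributes to GPT-6 Astra, and we follow its plan. Reversing a factor is a trick of Ljunggren \cite{Lj}. Filaseta \cite{Fi} deduced from the two sums above that if $f$ has coefficients $0,1$ then so does $u$. The paper \cite{Kog} counts the pairs $(g,h)$ modulo $2$, revealing the larger factor gradually and using the first place where the smaller one is not symmetric. Its saving comes from a congruence modulo $4$. That argument is specific to coefficients $0,1$, and more general distributions are left there for future work. We add two things. Lemmas~\ref{lem:typical} and~\ref{lem:twin} give an approximate form of Filaseta's observation for every $L$, and the linear relation above, through Lemma~\ref{lem:box}, takes the place of the congruence. The use of the first non-constant term of the series $h/h^*$ is familiar from Smyth's work on Mahler measure \cite{Sm}.

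In \S\ref{sec:gen} we fix notation and prove two lemmas which do not involve divisors. Both theorems are proved in \S\ref{sec:proof}, and \S\ref{sec:limits} comments on what the method leaves out.

\section{Generalities}\label{sec:gen}
Throughout, $B=\{1,\ldots,L\}$, and $\mP_n$ is the set of the $L^n$ monic polynomials of degree $n$ with coefficients in $B$. The coefficient of $X^i$ in a polynomial or power series $p$ is denoted by $p_i$. The constants $C,c>0$ depend only on $L$ and may change from line to line.

\subsection{Sums of independent variables}
Hoeffding's inequality \cite{Ho} states that a sum $S$ of at most $n$ independent random variables with values in $[0,M]$ satisfies
\begin{equation}\label{eq:hoeffding}
\PP(|S-\EE S|\ge t)\le 2e^{-2t^2/(nM^2)}\qquad(t>0).
\end{equation}
The Erd\H os--Littlewood--Offord inequality \cite{Er}, an immediate consequence of Sperner's theorem, states that for non-zero reals $x_1,\ldots,x_N$, any real $x$, and independent uniform signs,
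\begin{equation}\label{eq:elo}
\PP(\pm x_1\pm\cdots\pm x_N=x)\le 2^{-N}\binom{N}{\lfloor N/2\rfloor}\le N^{-1/2}.
\end{equation}

\subsection{Products modulo \texorpdfstring{$L$}{L}}
Let $p\in\ZZ[X]$ with $p_0\ne0$. Its \emph{reversal} is $p^*=X^{\deg p}p(1/X)$. Its \emph{reduction} $[p]$ is obtained by replacing each of $p_0,\ldots,p_{\deg p}$ with the element of $B$ congruent to it modulo $L$. Both operations preserve the degree, and we have $p^{**}=p$, $(pq)^*=p^*q^*$ and $[p]^*=[p^*]$.

Let $a\in\mP_d$, $b\in\mP_k$ and $v=[ab^*]$. Since $b^*$ has constant term $1$, we have $v_j\equiv a_j+\sum_{i<j}a_i(b^*)_{j-i}\pmod L$. This system is triangular, so for fixed $b$ and any $m\le d$,
\begin{equation}\label{eq:bijection}
(a_0,\ldots,a_{m-1})\mapsto(v_0,\ldots,v_{m-1})\quad\text{is a bijection of }B^m.
\end{equation}

Let $\mu=(L+1)/2$ and $\sigma^2$ be the mean and variance of a uniform element of $B$. For $p$ of degree $n$ put
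\[
Q(p)=\sum_{i=0}^n(p_i-\mu)^2,
\]
and call $p$ \emph{typical} if $|Q(p)-n\sigma^2|\le n^{2/3}$.

\begin{lemma}\label{lem:typical}
Let $n=d+k$ with $d,k\ge1$, and choose $f\in\mP_n$ and $(a,b)\in\mP_d\times\mP_k$ uniformly. Then each of $f$ and $v=[ab^*]$ is typical with probability at least $1-Ce^{-cn^{1/3}}$.
\end{lemma}
\begin{proof}
By \eqref{eq:bijection}, $v_0,\ldots,v_{d-1}$ are independent and uniform in $B$. Since $v^*=[ba^*]$, the same is true of $v_n,\ldots,v_{d+1}$. Thus $Q(v)=S+S'+(v_d-\mu)^2$, where $S$ and $S'$ are sums of $d$ and of $k$ independent variables with values in $[0,L^2]$ and mean $\sigma^2$. The last term is at most $L^2$, hence at most $t=n^{2/3}/3$ for large $n$. Apply \eqref{eq:hoeffding} with this $t$ to $S$ and to $S'$ separately. For $f$, apply it to the single sum $\sum_{i<n}(f_i-\mu)^2$.
\end{proof}

\subsection{Multiplying by a power series}
\begin{lemma}\label{lem:box}
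Let $R,w\in\ZZ[[X]]$. Suppose that $R_0\ne0$, and that $R_r\ne0$ for some $1\le r\le m/2$. Then there are at most $L^m(1-L^{-2})^{m/4}$ vectors $(v_0,\ldots,v_{m-1})\in B^m$ for which the first $m$ coefficients of $w+R\sum_{i<m}v_iX^i$ all lie in $B$.
\end{lemma}
\begin{proof}
Take $r$ minimal. For $0\le j<m-r$, the coefficient of $X^{j+r}$ is
\[
R_0v_{j+r}+R_rv_j+(\text{a function of }v_0,\ldots,v_{j-1}).
\]
As $(v_j,v_{j+r})$ runs over $B^2$, the largest and smallest values of this expression differ by $(|R_0|+|R_r|)(L-1)>L-1$, so they do not both lie in $B$. Hence, given $v_0,\ldots,v_{j-1}$, at most $L^2-1$ values of the pair $(v_j,v_{j+r})$ are allowed.

Now choose the coordinates in the following order. At each step let $j$ be the least index not yet used. If $j<m-r$, choose $v_j$ and $v_{j+r}$ together (all indices used so far are smaller than $j+r$). Otherwise choose $v_j$ alone. At most $r$ coordinates are chosen alone, so there are at least $(m-r)/2\ge m/4$ pairs, and each pair saves a factor $1-L^{-2}$.
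\end{proof}

\section{Reversing one factor}\label{sec:proof}
The first lemma is standard, see for instance \cite[\S2]{KZ}.

\begin{lemma}\label{lem:small}
For fixed $k\ge1$, the probability that a uniform $f\in\mP_n$ has a divisor of degree $k$ tends to $0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Every root $\alpha$ of $f$ satisfies $0<|\alpha|<L+1$. So a monic divisor of degree $k$, which has integer coefficients by Gauss's lemma, belongs to a finite set independent of $n$. It therefore suffices to show that $\PP(f(\alpha)=0)\to0$ for each fixed $\alpha\ne0$.

Take an $\RR$-linear map $\lambda\colon\CC\to\RR$ which vanishes at no power of $\alpha$. Condition on the set $I=\{i<n:f_i\in\{1,2\}\}$ and on the coefficients outside $I$. The equation $f(\alpha)=0$ then prescribes the value of $\sum_{i\in I}(2f_i-3)\lambda(\alpha^i)$, so by \eqref{eq:elo} it has probability at most $|I|^{-1/2}$. By \eqref{eq:hoeffding}, $|I|\ge n/L$ with probability tending to $1$.
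\end{proof}

\begin{lemma}\label{lem:twin}
Let $f=gh\in\mP_n$ with $g,h\in\ZZ[X]$. Put $u=gh^*$, $v=[u]$ and $e=u-v$. Then
\[
\sum_{i=0}^n|e_i|\le Q(f)-Q(v).
\]
\end{lemma}
\begin{proof}
Since $g_0h_0\ne0$, the polynomial $u$ has degree $n$ and $u_0\ne0$. From $u(1)=f(1)$ we get $\sum u_i=\sum f_i$, and from the coefficient of $X^n$ in $uu^*=ff^*$ we get $\sum u_i^2=\sum f_i^2$. Hence $Q(u)=Q(f)$. Further, $e_i$ is a multiple of $L$ and $2|v_i-\mu|\le L-1$, so
\[
(u_i-\mu)^2-(v_i-\mu)^2=e_i^2+2e_i(v_i-\mu)\ge|e_i|\,(|e_i|-L+1)\ge|e_i|.
\]
Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
Put $d=n-k$, $m=\lceil d/2\rceil$ and $s=\lfloor k/4\rfloor$. Since $k\le d$, we have $m\ge n/4$ and $s\le m/2$. For each $f\in\mP_n$ with a divisor of degree $k$, fix one factorization $f=gh$ with $g,h\in\ZZ[X]$ monic of degrees $d,k$. Let $u,v,e$ be as in Lemma~\ref{lem:twin}, and let $a=[g]\in\mP_d$ and $b=[h]\in\mP_k$. Then
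\[
f=[ab],\qquad v=[ab^*].
\]
In particular, $f\mapsto(a,b)$ is an injection into $\mP_d\times\mP_k$, a set of size $L^n$. Finally let $R=h/h^*$. Since $h^*$ has constant term $1$, we have $R\in\ZZ[[X]]$ and $R_0=h_0\ne0$. Moreover,
\begin{equation}\label{eq:R}
R=u^*/f^*\qquad\text{and}\qquad f=Ru=Re+Rv .
\end{equation}
We count the polynomials $f$ in three cases.

\subsubsection*{Case 1} One of $f$ and $v$ is not typical. By Lemma~\ref{lem:typical} and the injectivity of $f\mapsto(a,b)$, there are at most $Ce^{-cn^{1/3}}L^n$ such $f$.

\subsubsection*{Case 2} $R_j=0$ for all $1\le j\le s$. Then $h=Rh^*$ gives $h_j=h_0h_{k-j}$, and so $b_j\equiv b_0b_{k-j}\pmod L$, for these $j$. As $k-j>s$, the coefficients $b_1,\ldots,b_s$ are determined by the other coefficients of $b$. This leaves at most $L^{n-s}$ pairs $(a,b)$, hence at most $L^{n-s}$ such $f$.

\subsubsection*{Case 3} Both $f$ and $v$ are typical, and $R_r\ne0$ for some $1\le r\le s$. Lemma~\ref{lem:twin} gives $\sum|e_i|\le2n^{2/3}$. So $e$ is a sum of $\lfloor2n^{2/3}\rfloor$ terms from $\{0,\pm1,\pm X,\ldots,\pm X^n\}$, and the data
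\[
e,\qquad b,\qquad a_m,\ldots,a_{d-1}
\]
take at most $(2n+3)^{2n^{2/3}}L^{n-m}$ values. Fix these data.

The first $m$ coefficients of $a^*$ are $1,a_{d-1},\ldots,a_{d-m+1}$, and these are now known because $d-m+1\ge m$. Therefore we know, as integers, the first $m$ coefficients of
\[
f^*=[a^*b^*]\qquad\text{and}\qquad u^*=[a^*b]+X^ne(1/X).
\]
Since $f^*$ has constant term $1$, the first identity in \eqref{eq:R} shows that the data determine $R$ modulo $X^m$.

By the second identity in \eqref{eq:R}, the first $m$ coefficients of $Re+Rv$ lie in $B$. This condition involves $R$ and $v$ only modulo $X^m$. So Lemma~\ref{lem:box}, with $w=Re$, leaves at most $L^m(1-L^{-2})^{m/4}$ possibilities for $(v_0,\ldots,v_{m-1})$. By \eqref{eq:bijection}, each of them determines the missing coefficients $a_0,\ldots,a_{m-1}$, and hence $f=[ab]$. The number of $f$ in this case is therefore at most
\[
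(2n+3)^{2n^{2/3}}(1-L^{-2})^{n/16}L^n\le Ce^{-cn}L^n .
\]

Adding the three cases and dividing by $L^n$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irred}]
A reducible $f$ has a divisor of degree $k$ for some $1\le k\le n/2$. Fix $K$, and use Lemma~\ref{lem:small} for $k\le K$ and Theorem~\ref{thm:divisor} for $k>K$. Since $ne^{-cn^{1/3}}\to0$, we get
\[
\limsup_{n\to\infty}\PP(f\text{ is reducible})\le\sum_{k>K}L^{-\lfloor k/4\rfloor}.
\]
The right-hand side tends to $0$ as $K\to\infty$.
\end{proof}

\section{Remarks about Galois groups and other distributions}\label{sec:limits}
Bary-Soroker and Kozma also show, by a separate argument valid for every $L\ge2$, that the Galois group of $f$ is unlikely to be transitive without containing $A_n$ \cite[Theorem~2]{BK}. We have neither used nor reproved that result. Together with Theorem~\ref{thm:irred}, it implies that for every $L\ge2$ the group contains $A_n$ with probability tending to $1$. For $L>e^{12}$, Blachar, Breuillard and Kozma \cite{BBK} have shown that it is $S_n$ with probability tending to $1$.

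Our count depends on two properties of $B$. It is a complete system of residues, which gives Lemma~\ref{lem:typical}. It also contains, from each residue class, the member nearest to $\mu$, which gives Lemma~\ref{lem:twin}. As it stands, the argument therefore says nothing about non-uniform distributions or about coefficients $\pm1$.

\end{document}
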